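# ADAPTIVE CONFIDENCE SETS IN ARBITRARY MODELS AND METRICS

Claude

*Autonomous unpublished manuscript*

For an arbitrary i.i.d. model and an arbitrary metric, we show that honest confidence sets of a prescribed, parameter-dependent size exist if and only if certain pairs of composite hypotheses can be tested. The equivalence holds up to the logarithm of the metric entropy, a factor of order $\log n$ in the usual nonparametric settings. It follows that Le Cam's two-prior lower bound gives the minimax rate, up to logarithms, for every metric loss in every model of finite Kullback–Leibler radius. We deduce that density estimation and Gaussian white noise admit the same adaptive confidence sets, up to logarithms, in every metric and over every class of densities bounded above and below.

## 1. Introduction

Let $X_1,\dots,X_n$ be i.i.d. with law $P_\theta$, $\theta\in\Theta$, and suppose that we are interested in a quantity $\tau(\theta)$ with values in a metric space. An honest and adaptive confidence set contains $\tau(\theta)$ with high probability for every $\theta$. Its size should be at most $w(\theta)$, where $w$ is a prescribed function that is small at "regular" parameters. In the leading example $\theta$ is a density, the metric is the sup-norm on an interval, and $w$ equals $n^{-t/(2t+1)}$, times a power of $\log n$, at densities of Hölder smoothness $t$.

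By Low (1997), such bands do not exist over a union of Hölder balls. Giné and Nickl (2010) showed that they do exist over classes of self-similar densities. This raises the general question: *for which models, metrics and functions $w$ do adaptive confidence sets exist?*

Low's argument is of a type that goes back to Le Cam. One finds two priors $\pi_0,\pi_1$, with supports $A$ and $B$, such that

$$d(A,B)>\max_{\theta\in A}w(\theta)\qquad\text{and}\qquad \Big\|\int P_\theta^n\,d\pi_0-\int P_\theta^n\,d\pi_1\Big\|_{TV}\le\frac14. \tag{1.1}$$

A confidence set of size $w$ would tell $A$ from $B$, and this is impossible. Our main result is that, up to logarithms, *(1.1) is the only obstruction*. We assume no convexity, symmetry or smoothness, no relation between the metric and the model, and no existence of a good estimator. We only need a mild bound on the size of the problem. More precisely:

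(A) *If no pair of priors satisfies (1.1), then $O(n\log n)$ observations yield an honest confidence set of radius $O(w\log n)$.*

(B) *The minimax rate of estimation is, up to logarithms, the largest distance between the supports of two priors that cannot be told apart.*

(C) *Over any class of densities bounded above and below, and in any metric, adaptive confidence sets exist in the sampling model if and only if they exist in the white noise model, again up to logarithms.*

For real functionals we prove a version of (C) with constant factors. Statement (B) may be unexpected, since testing rates are usually faster than estimation rates. The explanation is that $A$ and $B$ may be finely interlaced, like the two halves of a code.

The link between confidence sets and tests has a long history. Robins and van der Vaart (2006) bound the diameter of an honest set from below by a testing rate and by an estimation rate. Matching constructions combine tests with an adaptive estimator that has to be obtained separately; see Hoffmann and Nickl (2011), Bull and Nickl (2013), Carpentier (2013) and Section 8.3 of Giné and Nickl (2016). The last step of our construction is of this kind. Bull (2012) studies how far self-similarity can be relaxed, and Cai and Low (2004) treat linear functionals. The existence question is still being settled one model at a time, recently by Aronow and Lopatto (2026) and Khan and Randrianarisoa (2026).

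Concerning (B), Donoho and Liu (1991) turn tests into estimators of a *real* functional by binary search; see also Polyanskiy and Wu (2019). In metric spaces, the method of Le Cam (1973) and Birgé (1983) takes a union bound over a net. Starting from tests with constant error probability, that method multiplies the sample size by the metric entropy $H$, which is typically a power of $n$. We replace $H$ by $\log H$. The proof uses the random partitions of Calinescu, Karloff and Rabani (2005), with a ball-ratio bound as in Mendel and Naor (2007). The new step is to run the tests for *all* partitions on the same data. This turns a distribution that puts mass $p$ near the truth into one that puts mass almost $\sqrt p$ near it.

Concerning (C), much of the literature on confidence sets uses white noise. Giné and Nickl (2010) work with samples, in part because asymptotic equivalence [Nussbaum (1996), Brown et al. (2004)] fails at smoothness $t\le1/2$ [Brown and Zhang (1998)]. Some agreement between the models is known to survive, for tests of two simple hypotheses [Ray and Schmidt-Hieber (2018)] and for second moments of likelihood ratios under a simple null [Kunisky (2020)]. We transfer arbitrary tests by the classical Fock space correspondence between Gaussian and Poisson functionals [see Last and Penrose (2011)], and then apply (A).

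Our procedures prove existence and are not meant to be computed. We do not know whether the logarithmic factors can be replaced by constants.

## 2. Notation and definitions

**2.1. Confidence balls and tests.** Let $(\mathcal M,d)$ be a separable metric space and let $\tau:\Theta\to\mathcal M$ be any map. Inside $d$ we write $\theta$ for $\tau(\theta)$, and distances to and between sets are infima. All procedures may be randomized. Let $w:\Theta\to(0,\infty]$. The value $w(\theta)=\infty$ means that only coverage is required at $\theta$.

DEFINITION 1. A confidence ball is a statistic $(\hat\tau,\hat r)$ with values in $\mathcal M\times[0,\infty]$. It is *$(w,\alpha)$-valid* if
$$\Pr_\theta\{d(\hat\tau,\theta)\le\hat r\le w(\theta)\}\ge1-\alpha\qquad\text{for every }\theta\in\Theta.$$

The first inequality expresses honesty and the second adaptivity. Nothing is lost by using balls, since a nonempty set lies in a ball whose radius is its diameter.

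DEFINITION 2. Two sets $A,B\subset\Theta$ are *$n$-distinguishable* if some test of $A$ against $B$, based on $n$ observations, errs with probability at most $1/3$ at every point of $A\cup B$.

By Hoeffding's inequality, a majority vote over $k$ independent repetitions reduces the error probability to $e^{-k/18}$.

Write $P^n_\pi=\int P_\theta^n\,d\pi(\theta)$ and $\|P-Q\|_{TV}=\sup_E|P(E)-Q(E)|$. For dominated models, the theorem of Le Cam and Kraft [Kraft (1955)] states that

$$\inf_\phi\Big(\sup_{A}E_\theta\phi+\sup_BE_\theta(1-\phi)\Big)=1-\inf_{\pi_0,\pi_1}\|P^n_{\pi_0}-P^n_{\pi_1}\|_{TV}, \tag{2.1}$$

where $\phi$ ranges over tests and $\pi_0,\pi_1$ over finitely supported priors on $A,B$.

**2.2. Samples and white noise.** Let $\mu$ be a $\sigma$-finite measure on a standard Borel space. Denote by $\mathcal F(a,b)$ the set of probability densities $f$ with $a\le f\le b$. In the *sampling model* an observation has law $f\,d\mu$. In the *white noise model* an observation is $f+W$, where $W$ is the isonormal process on $L^2(\mu)$. By sufficiency, $m$ such observations are equivalent to
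$$Y(h)=\langle h,f\rangle+m^{-1/2}W(h),\qquad h\in L^2(\mu).$$

## 3. Existence of adaptive confidence sets

**3.1. The assumptions.** Fix $n$ and $w$. The first condition is the criterion for existence.

CONDITION 1. For every $r>0$, every set $A\subset\{\theta:w(\theta)\le r\}$ is $n$-distinguishable from $\{\theta\in\Theta:d(\theta,A)>r\}$.

The second condition bounds the size of the problem by a number $H\ge2$, which will enter only through its logarithm.

CONDITION 2. The finite values of $w$ lie in $[r_0,2^Hr_0]$ for some $r_0>0$, and one of the following holds:

(a) $\tau(\Theta)$ can be covered by at most $e^H$ balls of radius $r_0$;

(b) there is a law $P_*$ such that $n\,\mathrm{KL}(P_\theta\|P_*)\le H$ for all $\theta$.

For a Hölder ball of positive order, with the sup-norm on a bounded interval and $r_0$ a negative power of $n$, part (a) holds with $H$ a power of $n$. For uniformly bounded densities on a finite measure space, part (b) holds with $H=O(n)$, *whatever the functional and the metric*.

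**3.2. The main result.**

THEOREM 1. (a) *If there is a $(w/2,1/3)$-valid confidence ball based on $n$ observations, then Condition 1 holds.*

(b) *Suppose that Conditions 1 and 2 hold. Let $0<\alpha\le1/3$ and $\ell=\log(H/\alpha)$. Then there is a $(C\ell w,\alpha)$-valid confidence ball based on at most $C\ell n$ observations, where $C$ is an absolute constant.*

For constant $w$ this is a statement about estimation. Define the minimax radius and the two-prior bound by
$$e_n=\inf\Big\{r:\ \sup_\theta\Pr_\theta\{d(\hat\tau,\theta)>r\}\le\tfrac13\ \text{ for some estimator }\hat\tau(X_1,\dots,X_n)\Big\},$$
$$\Delta_n=\sup\Big\{d(\operatorname{supp}\pi_0,\operatorname{supp}\pi_1):\ \|P^n_{\pi_0}-P^n_{\pi_1}\|_{TV}\le\tfrac14\Big\},$$
where the priors have finite support.

COROLLARY 1. *Suppose that $\mathrm{KL}(P_\theta\|P_*)\le\kappa$ for all $\theta$, and let $\ell=\log(2+n\kappa)$. Then, for an absolute constant $C$,*
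$$e_n\ge\Delta_n/2\qquad\text{and}\qquad e_{\lceil C\ell n\rceil}\le C\ell\,\Delta_n .$$

The first inequality is Le Cam's. The second says that it is always sharp up to logarithms.

We next turn to adaptation with a logarithmic penalty, as allowed in the definition of Giné and Nickl (2010). Let $\gamma:\Theta\to[0,\infty)$ be bounded, and put $w_{n,c}(\theta)=(\log n)^cn^{-\gamma(\theta)}$.

COROLLARY 2. *Let the model be dominated. Suppose that $\sup_\theta\mathrm{KL}(P_\theta\|P_*)<\infty$ for some $P_*$, or that the $\varepsilon$-entropy of $\tau(\Theta)$ is bounded by a polynomial in $1/\varepsilon$. The following statements are equivalent, each being read as holding for some $c\ge0$ and all large $n$:*

(i) *there is a $(w_{n,c},1/3)$-valid confidence ball based on $n$ observations;*

(ii) *there is a $(w_{n,c},1/n)$-valid confidence ball based on $n$ observations;*

(iii) *no pair of finitely supported priors satisfies (1.1) with $w=w_{n,c}$.*

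For example, let $\Theta$ be any class of densities on $\mathbb R$ contained in a Hölder ball of positive order. Let $d$ be the sup-norm on $[0,1]$, and let $\gamma(f)=t/(2t+1)$, where $t$ is the smoothness assigned to $f$. Then (iii) characterizes the classes that admit honest bands adapting uniformly in $t$. In this example one could also argue point by point on a grid. That route is not open for a general metric, such as an $L^1$, $L^2$ or Wasserstein distance.

REMARK 1. Theorem 1(b) is false if the sample size is not increased. Let $\Theta$ be the vertex set of a $D$-regular graph on $N$ vertices whose nontrivial eigenvalues have modulus at most $D/3$, with $D$ fixed and $d$ the graph distance. We observe once the unordered pair $\{\theta,\xi\}$, where $\xi$ is a uniform vertex.

By the expander mixing lemma, of two disjoint sets with no edge between them, the smaller has at most $N/3$ points. Deciding for that set whenever the pair meets it verifies Condition 1 with $w=1$. On the other hand, under the uniform prior $\theta$ and $\xi$ are exchangeable, and with probability tending to one their distance is of order $\log N$. Hence $e_1$ is of order $H=\log N$.

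**3.3. Density estimation and white noise.** Condition 1 involves only tests. So two models in which the same hypotheses can be tested have the same confidence sets, up to logarithms. We now apply this to the models of Section 2.2.

THEOREM 2. *Let $\Theta\subset\mathcal F(a,b)$ with $0<a\le b<\infty$, and let $n\ge2$. Let $\tau$ and $d$ be arbitrary, and let the finite values of $w$ lie in an interval $[r_0,2^nr_0]$. Suppose that one of the two models has a $(w,1/3)$-valid confidence ball based on $n$ observations. Then the other has a $(Cw\log n,1/n)$-valid confidence ball based on at most $Cn\log n$ observations, where $C$ depends only on $a$ and $b$.*

Tests are transferred by the next result, which also transfers every real statistic at the price of a constant factor.

THEOREM 3. *There is an absolute constant $K$ with the following property. Let $S$ be a real statistic based on either*

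(a) *$m$ white noise observations, where $n\ge6bm$ and $a\ge0$; or*

(b) *a sample of size $n$, where $m\ge6n/a$ and $a>0$.*

*Then there is a statistic $S^*$, based on a sample of size $n$ in case* (a) *and on $m$ white noise observations in case* (b)*, such that for every $f\in\mathcal F(a,b)$ and every closed interval $I$,*
$$\Pr_f\{S^*\notin I\}\le K\big(\Pr_f\{S\notin I\}^{3/2}+e^{-n/6}\big).$$

REMARK 2. Theorem 3 transfers bands whose width depends on both $f$ and the location. Suppose that at each of $J$ points $x$, with probability at least $1-\varepsilon$,
$$f(x)-w_f(x)\le L(x)\le f(x)\le U(x)\le f(x)+w_f(x).$$
Then $L^*(x)$ and $U^*(x)$ satisfy the same inequalities at all $J$ points simultaneously, with probability at least $1-2KJ(\varepsilon^{3/2}+e^{-n/6})$. Over a Hölder ball a grid of polynomial size suffices. Thus bands whose pointwise error probability is a sufficiently small power of $n$ transfer with no logarithmic loss.

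Theorem 2 cannot be obtained by simulating one experiment from the other. The following variant of the example of Brown and Zhang (1998) shows that, for general decision problems, even a polynomial increase of the sample size may not be enough.

PROPOSITION 1. *Let $0<t<1/2$. There are $\beta>0$ and finite classes $\Theta_n\subset\mathcal F(1/2,3/2)$, contained in a fixed $t$-Hölder ball on $[0,1]$, with the following property. For each of the two models there is a zero–one loss whose minimax risk tends to $0$ in that model with $n$ observations, and to $1$ in the other model with $\lceil n^{1+\beta}\rceil$ observations.*

## 4. Proofs

Sections 4.1 and 4.2 construct an estimator at a single scale, and Section 4.3 deduces Theorem 1 and its corollaries. Section 4.4 is independent of these.

**4.1. From two hypotheses to many.** In this subsection and the next we fix $r>0$ and a nonempty set $\Theta'\subset\Theta$ such that

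$$\text{any }A,B\subset\Theta'\text{ with }d(A,B)\ge2r\text{ are }n\text{-distinguishable.} \tag{4.1}$$

Put $\delta=(2e)^{-60}/80$, and let $k$ be the least integer with $e^{-k/18}\le\delta$. A *block* consists of $kn$ observations together with an independent randomization. With one block, the tests in (4.1) can be taken to have error probability at most $\delta$.

LEMMA 1. *Let $C_1,\dots,C_J\subset\Theta'$ have mutual distances at least $2r$. There is a statistic $D$ of one block such that $\Pr_\theta\{D\ne i\}\le4\delta$ whenever $\theta\in C_i$.*

PROOF. We use the standard decoding of the Hadamard code. For $\sigma\in\{-1,1\}^J$, test the union of the $C_i$ with $\sigma_i=1$ against the union of the others. This gives a statistic $\phi_\sigma\in\{-1,1\}$ with $\Pr_\theta\{\phi_\sigma\ne\sigma_i\}\le\delta$ for $\theta\in C_i$. All these tests use the same block.

Call $i$ plausible if $\phi_\sigma=\sigma_i$ for more than three quarters of all $\sigma$. Two distinct coordinates of $\sigma$ agree for exactly half of all $\sigma$, so at most one index is plausible. Let $D$ be that index if it exists, and $1$ otherwise. If $\theta\in C_i$, the fraction of $\sigma$ with $\phi_\sigma\neq\sigma_i$ has mean at most $\delta$. Markov's inequality completes the proof. □

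LEMMA 2. *If $n\,\mathrm{KL}(P_\theta\|P_*)\le H$ on $\Theta'$, then $\tau(\Theta')$ can be covered by at most $\exp(2kH+2)$ balls of radius $2r$.*

PROOF. Take $J$ points of $\Theta'$ at mutual distances at least $2r$, and choose one of them uniformly. By Lemma 1, one block identifies it with probability at least $1/2$. The mutual information between the point and the block is at most $kH$. Fano's inequality gives $\frac12\log J\le kH+\log2$. A maximal set of such points provides the centers. □

**4.2. Estimation at a single scale.** Let $U\subset\mathcal M$ be a finite set such that every $\theta\in\Theta'$ is within $2r$ of a point of $U$. Write $B(\theta,s)=\{u\in U:d(\theta,u)\le s\}$. The next lemma is the key step.

LEMMA 3. *Let $Q$ be a strictly positive probability on $U$, and let $R\ge2r$. From one block we can compute a probability $Q'$ on $U$, taking finitely many values, such that for every $\theta\in\Theta'$,*
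$$\Pr_\theta\Big\{Q'\big(B(\theta,R+2r)\big)\ge0.95\sqrt{Q\big(B(\theta,R)\big)}\Big\}\ge1-80\delta .$$

PROOF. Attach to the points $u\in U$ independent exponential variables with rates $Q(u)$. Let $\omega$ be the ordering of $U$ by increasing values of these variables. The first element of a nonempty set $V\subset U$ then has law $Q(\cdot\mid V)$. Independently, choose $s$ uniformly from $\{R,R+2r\}$. Denote by $\nu$ the law of $(\omega,s)$, which is a probability on a finite set.

For each $(\omega,s)$ and each $u\in U$ define the cell
$$C_u=\{\theta\in\Theta':\ d(\theta,u)\le s,\ \ d(\theta,v)>s+2r\text{ for all }v\text{ preceding }u\}.$$
If $u$ precedes $u'$, then points of $C_u$ are within $s$ of $u$, while points of $C_{u'}$ are farther than $s+2r$ from $u$. So the cells have mutual distances at least $2r$. Let $D_{\omega,s}\in U$ be the corresponding statistic from Lemma 1. Compute all these statistics on the same block, and set
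$$Q'(u)=\nu\{(\omega,s):D_{\omega,s}=u\}.$$

Now fix $\theta\in\Theta'$, and let $G$ be the nonrandom set of pairs $(\omega,s)$ for which $\theta$ lies in some cell. A pair belongs to $G$ exactly when the first element of $B(\theta,s+2r)$ lies in $B(\theta,s)$. With $q_j=Q(B(\theta,R+2jr))>0$, we obtain
$$\nu(G)=\frac12\Big(\frac{q_0}{q_1}+\frac{q_1}{q_2}\Big)\ge\sqrt{\frac{q_0}{q_2}}\ge\sqrt{q_0}.$$

Let $G'\subset G$ be the random set of pairs for which $D_{\omega,s}$ is not the label of the cell containing $\theta$. By Lemma 1, $E_\theta\,\nu(G')\le4\delta\,\nu(G)$. Hence $\nu(G')\le\nu(G)/20$ with probability at least $1-80\delta$. On $G\setminus G'$ we have $d(\theta,D_{\omega,s})\le s\le R+2r$, and the lemma follows. □

PROPOSITION 2. *Assume (4.1), and let $\log|U|\le H'$ with $H'\ge1$. For every integer $T\ge10\log_2(10H')$ there is an estimator $\hat u\in U$, based on $T$ blocks, such that*
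$$\Pr_\theta\{d(\hat u,\theta)>6(T+1)r\}\le e^{-T}\qquad\text{for every }\theta\in\Theta'.$$

PROOF. Let $Q_0$ be uniform on $U$, and put $R_t=2(t+1)r$. In round $t=1,\dots,T$, apply Lemma 3 to $Q_{t-1}$, $R_{t-1}$ and a fresh block. With the resulting $Q'$, set
$$Q_t=0.95\,Q'+0.05\,Q_{t-1}.$$
Let $\bar Q=T^{-1}\sum_{t=1}^TQ_t$. Take for $\hat u$ any point of $U$ whose closed ball of radius $2R_T$ has $\bar Q$-mass greater than $1/2$, and an arbitrary point of $U$ if there is none.

Fix $\theta\in\Theta'$ and put $p_t=Q_t(B(\theta,R_t))$, so that $p_0\ge e^{-H'}$. Call a round successful if the event in Lemma 3 occurs. Then
$$p_t\ge0.9\sqrt{p_{t-1}}\ \text{ in a successful round},\qquad p_t\ge p_{t-1}/20\ \text{ in every round}.$$
Given the past, a round fails with probability at most $80\delta$. The number $F$ of failures therefore satisfies
$$\Pr_\theta\{F>T/60\}\le2^T(80\delta)^{T/60}=e^{-T}.$$

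Assume from now on that $F\le T/60$. Put $z_t=\max\{\log(0.81/p_t),\,0.1\}$, so that $z_0\le H'$. In a successful round $z_t\le\max\{z_{t-1}/2,\,0.1\}$. In every round $z_t\le z_{t-1}+3\le2^5z_{t-1}$.

Let $V$ be the number of successful rounds that end with $z_t>0.1$. Each of these at least halves $z$, and the other successful rounds do not increase it. Thus $0.1\le z_T\le H'2^{5F-V}$. The number of rounds ending with $z_t>0.1$ is consequently at most
$$V+F\le6F+\log_2(10H')\le T/5 .$$
In all other rounds $p_t\ge0.81e^{-0.1}>0.7$. It follows that $\bar Q(B(\theta,R_T))>0.8\cdot0.7>1/2$.

Every point of $B(\theta,R_T)$ is therefore an admissible choice of $\hat u$. Conversely, the ball of radius $2R_T$ about any admissible choice meets $B(\theta,R_T)$, since both have mass greater than $1/2$. Hence $d(\hat u,\theta)\le3R_T=6(T+1)r$. □

**4.3. Proof of Theorem 1 and its corollaries.**

PROOF OF THEOREM 1. (a) Let $A\subset\{w\le r\}$. Decide for $A$ if $\hat r\le r/2$ and $d(\hat\tau,A)\le r/2$. Suppose that the event in Definition 1 occurs, with $w/2$ in place of $w$. If $\theta\in A$, we decide for $A$. If we decide for $A$, then $d(\theta,A)\le\hat r+r/2\le r$. So both error probabilities are at most $1/3$.

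(b) For $j=0,\dots,\lceil H\rceil$ let $r_j=2^jr_0$ and $\Theta_j=\{w\le r_j\}$, discarding indices for which $\Theta_j$ is empty. Condition 1 implies (4.1) for $\Theta'=\Theta_j$ and $r=r_j$. By Condition 2(a), or by Condition 2(b) and Lemma 2, Proposition 2 applies with $H'=2kH+2$.

Let $T$ be the least integer with
$$T\ge10\log_2(10H')\qquad\text{and}\qquad(H+4)e^{-T}\le\alpha.$$
Then $T$ is at most an absolute constant times $\ell$. Put $\rho_j=6(T+1)r_j$, and compute the estimators $\hat u_j$ of Proposition 2 for all $j$ from the same $T$ blocks.

Conditionally on these blocks, consider the sets
$$A_j=\{\theta\in\Theta_j:d(\theta,\hat u_j)\le\rho_j\},\qquad B_j=\{\theta\in\Theta:d(\theta,\hat u_j)>\rho_j+r_j\}.$$
They are $n$-distinguishable by Condition 1. Using $18Tn$ further observations, test $A_j$ against $B_j$ for each $j$, with error probability at most $e^{-T}$. Let $\hat\jmath$ be the least index for which $A_j$ is accepted, and set
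$$(\hat\tau,\hat r)=(\hat u_{\hat\jmath},\ \rho_{\hat\jmath}+r_{\hat\jmath}).$$
If no $A_j$ is accepted, set $\hat r=\infty$ and choose $\hat\tau$ arbitrarily.

Coverage fails only if some $A_j$ is accepted while $\theta\in B_j$. This has probability at most $(H+2)e^{-T}$, for every $\theta\in\Theta$.

If $w(\theta)<\infty$, let $j$ be the least index with $r_j\ge w(\theta)$, so that $r_j\le2w(\theta)$. With probability at least $1-2e^{-T}$, we have $\theta\in A_j$ and $A_j$ is accepted. In that case $\hat r\le(12T+14)w(\theta)$. The two failure probabilities add up to at most $\alpha$, and we have used $(k+18)Tn$ observations. □

For the corollaries we note two facts. First, mixtures over $n$-distinguishable sets are at total variation distance at least $1/3$. Second, in a dominated model,

$$\begin{gathered}\text{if }\|P^n_{\pi_0}-P^n_{\pi_1}\|_{TV}>1/4\text{ for all finitely supported priors on }A\text{ and }B,\\ \text{then }A\text{ and }B\text{ are }100n\text{-distinguishable.}\end{gathered} \tag{4.2}$$

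Indeed, (2.1) gives a test with $\inf_BE_\theta\phi-\sup_AE_\theta\phi\ge1/5$. By Chebyshev's inequality, the average of 100 independent copies of $\phi$ deviates from its mean by $1/10$ or more with probability at most $1/4$. It remains to threshold this average.

PROOF OF COROLLARY 1. An estimator of radius $r<d(A,B)/2$ distinguishes $A$ from $B$. This gives the first inequality.

For the second, let $2r>\Delta_n$. The model is dominated by $P_*$, so (4.2) shows that (4.1) holds for $\Theta'=\Theta$ with $100n$ in place of $n$. Apply Lemma 2 with $H=100(2+n\kappa)$, and then Proposition 2 with the least admissible $T$. This $T$ is of order $\ell$ and does not depend on $r$. We obtain $e_{100kTn}\le6(T+1)r$, and let $r\downarrow\Delta_n/2$. □

PROOF OF COROLLARY 2. Clearly (ii) implies (i). If (i) holds, Theorem 1(a) gives Condition 1 for $2w_{n,c}$, and hence (iii) with $c+1$ in place of $c$.

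Assume (iii). By (4.2), Condition 1 holds for $w_{n,c}$ with $100n$ observations. Condition 2 holds with $r_0=n^{-\sup\gamma}$ and $H$ a power of $n$. Theorem 1(b) gives a $(C'w_{n,c}\log n,\,n^{-2})$-valid ball based on at most $C'n\log n$ observations. Given $N$ observations, use this ball with $n=\lfloor N/(C'\log N)\rfloor$. Since $\gamma$ is bounded, it is $(w_{N,c'},1/N)$-valid for some $c'$ and all large $N$. □

**4.4. Proof of Theorem 3.** Let $G_f$ be the law of $Y$. Let $\Pi_f$ be the law of a Poisson process $N$ with intensity measure $\lambda f\,d\mu$. We consider two cases, in each of which $P_f$ is the source and $Q_f$ the target:

(a) $\lambda\ge3bm$, with $(P_f,Q_f)=(G_f,\Pi_f)$ and $(p,q)=(4/3,2)$;

(b) $m\ge3\lambda/a$, with $(P_f,Q_f)=(\Pi_f,G_f)$ and $(p,q)=(2,4)$.

LEMMA 4. *In both cases there is a map $\Gamma$ from bounded statistics of the source to statistics of the target, not depending on $f$, such that for every $f\in\mathcal F(a,b)$ the map is linear modulo $Q_f$-null sets, $\Gamma1=1$, and*
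$$\|\Gamma g\|_{L^q(Q_f)}\le\|g\|_{L^p(P_f)}. \tag{4.3}$$

PROOF. *Step 1: exponential statistics.* For bounded $h$ with support of finite measure, put
$$\mathcal E_h=\exp\Big(Y(h)-\frac{\|h\|_2^2}{2m}\Big),\qquad \mathcal E_h^*=\prod_{x\in N}\Big(1+\frac{h(x)}\lambda\Big).$$
Fix $f$. For $v>0$ define $Z_h^v=\exp(\langle h,f\rangle+\sqrt v\,W(h)-v\|h\|_2^2/2)$, so that $\mathcal E_h=Z_h^{1/m}$ under $G_f$. Direct calculation gives
$$E Z_h^vZ_{h'}^v=e^{\langle h+h',f\rangle}\exp\Big(v\int hh'\,d\mu\Big),\qquad E\,\mathcal E^*_h\mathcal E^*_{h'}=e^{\langle h+h',f\rangle}\exp\Big(\int hh'\frac f\lambda\,d\mu\Big).$$
If $0\preceq M\preceq M'$ in the positive semidefinite order, then the entrywise exponentials of $M$ and $M'$ are ordered in the same way, by the Schur product theorem. Hence, for finite sums,
$$\Big\|\sum c_iZ_{h_i}^{v}\Big\|_2\le\Big\|\sum c_i\mathcal E^*_{h_i}\Big\|_2\ \text{ if }v\le a/\lambda,\qquad \Big\|\sum c_i\mathcal E^*_{h_i}\Big\|_2\le\Big\|\sum c_iZ_{h_i}^{v}\Big\|_2\ \text{ if }v\ge b/\lambda.$$

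The Ornstein–Uhlenbeck operator with correlation $3^{-1/2}$ maps $Z_h^v$ to $Z_h^{v/3}$. By Nelson's (1973) hypercontractivity theorem, it is a contraction from $L^{4/3}$ to $L^2$ and from $L^2$ to $L^4$. In case (a) we therefore have
$$\Big\|\sum c_i\mathcal E^*_{h_i}\Big\|_2\le\Big\|\sum c_iZ_{h_i}^{1/(3m)}\Big\|_2\le\Big\|\sum c_i\mathcal E_{h_i}\Big\|_{4/3},$$
and in case (b)
$$\Big\|\sum c_i\mathcal E_{h_i}\Big\|_4\le\Big\|\sum c_iZ_{h_i}^{3/m}\Big\|_2\le\Big\|\sum c_i\mathcal E^*_{h_i}\Big\|_2 .$$
Define $\Gamma\mathcal E_h=\mathcal E_h^*$ in case (a) and $\Gamma\mathcal E^*_h=\mathcal E_h$ in case (b), and extend linearly. The last two displays show that $\Gamma$ is well defined on the linear span and satisfies (4.3) there. Taking $h=0$ gives $\Gamma1=1$.

*Step 2: one extension for all $f$.* Let $(f_i)_{i\ge1}$ be $L^1$-dense in $\mathcal F(a,b)$. Put $\bar P=\sum2^{-i}P_{f_i}$ and $\bar Q=\sum2^{-i}Q_{f_i}$. The exponential statistics lie in $L^2(\bar P)$. Their span is dense, because if $g$ is orthogonal to all of them, then the finite signed measure $g\,d\bar P$ has zero Laplace functional.

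Since $p\le2\le q$, Step 1 shows that $\Gamma$ extends to a contraction from $L^2(\bar P)$ to $L^2(\bar Q)$. Approximation and Fatou's lemma give (4.3) for bounded $g$ and each $f_i$.

Given $f$, take a sequence of the $f_i$ converging to $f$ in $L^1$, and hence in $L^2$. Along it, $P_{f_i}\to P_f$ and $Q_{f_i}\to Q_f$ in total variation. In particular $Q_f\ll\bar Q$. Passing to the limit with $\min(|\Gamma g|,M)$ in place of $\Gamma g$, and then letting $M\to\infty$, proves (4.3) for $f$. □

We use the following maximal inequality [Billingsley (1999), Theorem 10.2]. Let $Z_0=0$, let $u_l\ge0$, and suppose that $E|Z_j-Z_i|^q\le(\sum_{i<l\le j}u_l)^{3/2}$ for all $0\le i<j\le J$. Then
$$\Pr\Big\{\max_{j\le J}|Z_j|\ge\tfrac12\Big\}\le K_q\Big(\sum_{l\le J}u_l\Big)^{3/2}, \tag{4.4}$$
where $K_q$ depends only on $q$.

PROOF OF THEOREM 3. First let $S$ be a possibly randomized statistic of the source $P_f$. For rational $t$, let $g_t$ be the conditional probability of $\{S\le t\}$ given the data. Define
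$$Z(t)=\Gamma g_t,\qquad S^*=\inf\{t\in\mathbb Q:Z(t)\ge1/2\}.$$
For $0\le g\le1$, inequality (4.3) gives $E_f|\Gamma g|^q\le(E_fg)^{3/2}$ in both cases. We apply this to $g_t$, to $g_t-g_s$ for $s<t$, and to $1-g_t$.

If $S^*<x$, then $Z(t)\ge1/2$ for some rational $t<x$. Applying (4.4) to increasing finite sets of such rationals gives
$$\Pr_f\{S^*<x\}\le K_q\Pr_f\{S<x\}^{3/2}.$$
If $S^*>t$ with $t$ rational, then $\Gamma(1-g_t)=1-Z(t)>1/2$. Markov's inequality, followed by $t\downarrow x$, gives
$$\Pr_f\{S^*>x\}\le16\Pr_f\{S>x\}^{3/2}.$$
Thus $S^*$ is almost surely finite, and $\Pr_f\{S^*\notin I\}\le(K_q+16)\Pr_f\{S\notin I\}^{3/2}$.

It remains to pass between Poisson processes and samples. In case (a) take $\lambda=n/2$. A sample of size $n$ simulates $N$, unless an independent Poisson$(n/2)$ variable exceeds $n$. In case (b) take $\lambda=2n$. The points of $N$, in random order, provide a sample of size $n$, unless there are fewer than $n$ of them. By Chernoff's bound both exceptional events have probability at most $e^{-n/6}$. We define the statistic concerned to be $0$ on these events and enlarge the constant. □

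**4.5. Remaining proofs.**

PROOF OF THEOREM 2. By Theorem 1(a), Condition 1 holds for $2w$ in the first model. Repeat each test a constant number of times, and apply Theorem 3 to the majority vote, with $I=\{0\}$ and $I=\{1\}$. If the number of repetitions and the new sample size are increased by sufficiently large factors depending on $a,b$, the resulting error probabilities are at most $1/3$. So Condition 1 holds for $2w$ in the second model with $C(a,b)n$ observations.

In the sampling model, any two laws are at Kullback–Leibler divergence at most $\log(b/a)$. In the white noise model, the divergence of one observation from pure noise is $\|f\|_2^2/2\le b/2$. Hence Condition 2(b) holds with $H=C'(a,b)n$. Apply Theorem 1(b) with $\alpha=1/(2n)$. □

PROOF OF PROPOSITION 1. Choose $\beta>0$ with $2t(1+3\beta)<1$. Put $N=\lceil n^{1+3\beta}\rceil$, $m=\lceil n^{1+\beta}\rceil$ and $\varepsilon=N^{-t}$, so that $n\varepsilon^2\to\infty$. Let $\psi$ be smooth and supported in $(0,1)$, with $\int\psi=0$, $|\psi|\le1/2$ and $c=\int\psi^2>0$. With $\psi_j(x)=\psi(Nx-j)$, let $\Theta_n$ consist of the densities
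$$f_\sigma=1+\varepsilon\sum_{j=0}^{N-1}\sigma_j\psi_j,\qquad\sigma\in\{-1,1\}^N.$$
They lie in a fixed $t$-Hölder ball.

With $l$ white noise observations, the independent variables $\xi_j\sim N(s_l\sigma_j,1)$ are sufficient, where $s_l^2=cl\varepsilon^2/N$. For the lower bounds we use the uniform prior on $\sigma$. In both models the posterior is then a product measure.

*A problem that favors sampling.* The task is to find $v\in\mathbb R^N$ with $\|v\|_1\le n$, $\|v\|_2^2\le n$ and $\langle v,\sigma\rangle\ge cn\varepsilon/2$.

From a sample of size $n$ take $v_j=\sum_i\psi_j(X_i)$. The first constraint always holds. The second holds with probability tending to one, since the expected number of pairs of observations in a common interval $[j/N,(j+1)/N]$ is at most $n^2/N=o(n)$. Finally, $\langle v,\sigma\rangle$ has mean $cn\varepsilon$ and variance at most $n=o(n^2\varepsilon^2)$.

With $m$ white noise observations, the posterior mean of $\sigma_j$ is $\tanh(s_m\xi_j)$. With probability tending to one, $\max_j|\xi_j|\le2\sqrt{\log N}$. For every $v$ satisfying the norm constraints, $\langle v,\sigma\rangle$ then has posterior mean at most $2ns_m\sqrt{\log N}=o(n\varepsilon)$ and posterior variance at most $n$. So the probability of success tends to zero.

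*A problem that favors white noise.* The task is to find $v\in\{-1,1\}^N$ with $\langle v,\sigma\rangle\ge Ns_n/2$. Note that $s_n\to0$ and $\sqrt N=o(Ns_n)$.

With $n$ white noise observations take $v_j=\operatorname{sign}\xi_j$. Then $\langle v,\sigma\rangle$ has mean $(\sqrt{2/\pi}+o(1))Ns_n$ and variance at most $N$. So the probability of success tends to one.

With a sample of size $m$, the posterior mean of $\sigma_j$ is $\tanh\big(\sum_i\operatorname{artanh}(\varepsilon\psi_j(X_i))\big)$. Its modulus is at most $\varepsilon$ times the number of observations in $[j/N,(j+1)/N]$. Hence $\langle v,\sigma\rangle$ has posterior mean at most $m\varepsilon=o(Ns_n)$ and posterior variance at most $N$. So the probability of success tends to zero. □
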